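\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{asmR}{Assumption (R)}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{On the combinatorial Loewner property of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the boundary of a random group has the combinatorial Loewner property asymptotically almost surely, in the few relator model and in Gromov's model at every sufficiently small density. For these groups, the first $\ell^p$-cohomology is non-zero exactly when $p$ exceeds the conformal dimension of the boundary. In particular, a random group with at least two more generators than relators has conformal dimension strictly less than $2$.
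\end{abstract}

\section{Introduction}

Much of the quasiconformal analysis behind Mostow rigidity extends to the Loewner spaces of Heinonen and Koskela \cite{HK98}. Among boundaries of hyperbolic groups, the classical examples come from rank one symmetric spaces and from Fuchsian buildings \cite{BP99}. Kleiner \cite{Kle06} introduced a discrete and quasisymmetrically invariant version of the Loewner condition, the \emph{combinatorial Loewner property}. It requires that the combinatorial modulus of the curves joining two continua be controlled by their relative distance $\Delta$, uniformly in the level $n$ of the discretization:
\begin{equation*}\label{eq_CLP}\tag*{CLP}
\phi\left(\Delta(X,X')^{-1}\right)\le \Mod_n(X,X')\le\psi\left(\Delta(X,X')^{-1}\right).
\end{equation*}
Every compact Loewner space satisfies \ref{eq_CLP}, see \cite{BK13}. The converse is false \cite{AE24}, and according to the recent preprints \cite{SC1,SC2} it fails even for the standard Sierpi\'nski carpet.

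A basic problem is to decide which hyperbolic groups have a boundary satisfying \ref{eq_CLP}. Bourdon and Kleiner \cite{BK13} verified it for certain Coxeter groups, and Clais \cite{Cla16} for certain right-angled buildings. Both proofs use the symmetries in walls to join curves together. In the opposite direction, \cite{BK15} gives a flexible construction of groups for which \ref{eq_CLP} fails, and the discussion of Coxeter groups in \cite[Section 1.2]{BK13} records the expectation that it ``should be a highly non-generic property''.

For generic groups themselves, that is, for random groups in the sense of Gromov \cite{Gro93}, the problem has to our knowledge been open in every model. The closest earlier results estimate the conformal dimension $Q$ of the boundary. For relators of length $\ell\to+\infty$, Mackay \cite{Mac12,Mac16} proved that $Q=2+o(1)$ in the few relator model, and that $Q$ is of order $d\ell/|\log d|$ at density $d<1/8$; see \cite{Fro22,Opp26} for higher densities. Estimates of this kind do not decide \ref{eq_CLP}, which is a statement at the exact, unknown, exponent $Q$. We prove that \ref{eq_CLP} holds asymptotically almost surely for every number of relators between one and a small positive density; see Theorem \ref{thm_main}. We also identify $Q$ with the critical exponent of the first $\ell^p$-cohomology.

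The proof runs as follows. The goal is a discrete Poincar\'e inequality at the exponent $Q$ whose constant does not depend on the number of scales. If no such inequality holds, then a blow-up of almost extremal functions yields a non-trivial function on the group which is constant, up to a controlled error, along most curves of the boundary and along all their translates. Every curve bounds a branching system of relator cells. From these systems we extract a stationary random chain of cells, whose entropy is bounded below in terms of $Q$. A lower bound for $Q$ with the right leading constant shows that this entropy is nearly maximal. The values of the function along the translates of the chain then form a random element of $\mathbb{R}^G$ whose law is almost invariant under the generators. Non-amenability forces this law to have a constant function as an atom, which is a contradiction. Thus an approximate value of $Q$ suffices to prove an exact statement at $Q$.

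The letter $C$ denotes a positive constant whose value may vary, and $a\lesssim b$ means $a\le Cb$. We write $a\asymp b$ if $a\lesssim b\lesssim a$. Unless stated otherwise, constants may depend on the group, and subscripts indicate further dependence. The exception is $C_m$, which depends \emph{only} on the number $m$ of generators. The conjugate exponent of $p$ is $p'$, and $\#A$ is the number of elements of $A$.

\section{Statement of main results}

Fix $m\ge2$, and put $S=\{s_1^{\pm1},\ldots,s_m^{\pm1}\}$ and $q=2m-1$. A \emph{random group} with $N=N(\ell)$ relators is
$$G=\langle s_1,\ldots,s_m\mid \mathsf{r}_1,\ldots,\mathsf{r}_N\rangle,$$
where the $\mathsf{r}_i$ are independent and uniformly distributed among the cyclically reduced words of length $\ell$. Everything below also applies to words of length at most $\ell$. Constant $N$ gives the few relator model, and $N=\lfloor q^{d\ell}\rfloor$ gives the model at density $d$. A property holds asymptotically almost surely (a.a.s.) if its probability tends to $1$ as $\ell\to+\infty$.

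Let $G$ be a one-ended hyperbolic group, with word length $|\cdot|$ and Gromov product $(\cdot|\cdot)$ based at the identity $1$. We equip $Z=\partial G$ with a visual metric $d(\xi,\zeta)\asymp\theta^{(\xi|\zeta)}$ of diameter one, where $\theta\in(0,1)$, and put $\delta_n=\theta^n$. The space $Z$ is Ahlfors $\alpha$-regular for some $\alpha$ by \cite{Coo93}. By \cite{BoK05} it is linearly connected, that is, any $\xi,\zeta$ are joined by a curve of diameter at most $Cd(\xi,\zeta)$. The \emph{conformal dimension} $Q$ is the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to $d$.

By \cite{HyK12}, after repeating generations if necessary, there are nested finite Borel partitions $\cD_n$ of $Z$, $n\ge0$, such that each $D\in\cD_n$ lies between two concentric balls of radii $\delta_n/C$ and $C\delta_n$. We call $D$ a \emph{cube} of level $n$. For a family $\cF$ of curves, let
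$$\Mod_n(\cF)=\inf\Big\{\sum_{D\in\cD_n}\rho(D)^Q:\ \rho\ge0,\ \sum_{D\cap\gamma\ne\emptyset}\rho(D)\ge1\text{ for all }\gamma\in\cF\Big\}.$$
The functions $\rho$ in this infimum are called admissible. We write $\Mod_n(X,X')$ if $\cF$ consists of the curves joining $X$ to $X'$, and
$$\Delta(X,X')=\frac{\dist(X,X')}{\min\{\diam X,\diam X'\}}.$$
We say that $Z$ has the \emph{combinatorial $Q$-Loewner property} if $Q>1$ and there are positive increasing functions $\phi,\psi$ on $(0,+\infty)$, with $\psi(0+)=0$, such that \ref{eq_CLP} holds for all disjoint continua $X,X'$ and all $n$ with $\delta_n\le\min\{\diam X,\diam X'\}$. This does not depend on the discretization, see \cite[Section 2]{BK13}.

For $p\in[1,+\infty)$, the first $\ell^p$-cohomology is
$$\ell^pH^1(G)=\{F:G\to\mathbb{R}\ :\ F(\cdot\,s)-F\in\ell^p(G)\text{ for all }s\in S\}\,/\,(\ell^p(G)+\mathbb{R}).$$
Bourdon and Pajot \cite{BP03} proved that it is isomorphic to the space of functions $f$ on $Z$, modulo constants, with
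\begin{equation}\label{eq_Besov}
\int_Z\int_Z\frac{|f(\xi)-f(\zeta)|^p}{d(\xi,\zeta)^{2\alpha}}\,\mathrm{d}\mathcal{H}^\alpha(\xi)\,\mathrm{d}\mathcal{H}^\alpha(\zeta)<+\infty,
\end{equation}
and that
\begin{equation}\label{eq_BP}
\ell^pH^1(G)\ne0\quad\text{for every }p>Q.
\end{equation}

Our main result is the following.

\begin{theorem}\label{thm_main}
For every $m\ge2$ there exists $d_m>0$ such that, if $1\le N(\ell)\le(2m-1)^{d_m\ell}$, then a.a.s.\ the random group $G$ is hyperbolic and one-ended, and
\begin{enumerate}[label=(\roman*)]
\item $\partial G$ has the combinatorial $Q$-Loewner property;
\item for $p\in[1,+\infty)$, we have $\ell^pH^1(G)\ne0$ if and only if $p>Q$.
\end{enumerate}
\end{theorem}

In the few relator model, the bounds of \cite[Theorem 1.5]{Mac16} lie on either side of $2$. The first $\ell^2$-Betti number $b_1^{(2)}$ decides on which side $Q$ lies.

\begin{corollary}\label{cor_two}
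In the setting of Theorem \ref{thm_main}, a.a.s.\ we have $Q<2$ if and only if $b_1^{(2)}(G)>0$. In particular, $Q<2$ a.a.s.\ if $N\le m-2$.
\end{corollary}

\begin{proof}
Since $G$ is non-amenable, $\ell^2H^1(G)\neq0$ if and only if $b_1^{(2)}(G)>0$, see \cite{BV97}. Apply Theorem \ref{thm_main} (ii) and the deficiency bound $b_1^{(2)}(G)\ge m-N-1$, see \cite[Chapter 7]{Luc02}.
\end{proof}

\begin{remark}
We do not treat the densities between $d_m$ and $1/2$, and we do not decide whether $\partial G$ is quasisymmetric to a Loewner space. The functions $\phi,\psi$ depend on $G$.
\end{remark}

We now describe the three ingredients of the proof, all of which are deterministic. Consider a presentation whose relators are cyclically reduced with lengths in $[0.99\ell,\ell]$. Let $R$ be the list of all cyclic permutations of the relators and of their inverses, and let $R(v)$ consist of the entries of $R$ that begin with the word $v$. Given $\varepsilon\in(0,1/100)$, put
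$$T=\#R=2\sum_i|\mathsf{r}_i|,\qquad t=\lfloor\log_qT\rfloor,\qquad P=3t,\qquad b=\lfloor\varepsilon t\rfloor,\qquad K=\frac{\ell}{t}.$$

\begin{asmR}
We have $\min\{K,t\}\ge K_0$, and for reduced words $v$,
\begin{align*}
&\#R(v)\le1&&\text{if }|v|=P,\label{eq_SC}\tag*{SC}\\
&\#R(v)\le4t^2&&\text{if }|v|=t,\label{eq_UB}\tag*{UB}\\
&\#R(v)\ge Tq^{-14b}&&\text{if }|v|\le13b.\label{eq_LB}\tag*{LB}
\end{align*}
Moreover, $s_1^2$ and $s_2^2$ freely generate a subgroup of $G$.
\end{asmR}

Here $\varepsilon=\varepsilon(m)$ is a sufficiently small constant, and $K_0=K_0(m,\varepsilon)\ge10^4$ is sufficiently large. Both are determined by the proofs below. Condition \ref{eq_SC} implies $C'(1/100)$, so under (R) the group $G$ is non-elementary hyperbolic.

The first ingredient is a lower bound for $Q$. For polynomially many random relators such a bound is due to Mackay \cite{Mac16}. We need a leading constant close to one at positive density as well.

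\begin{theorem}\label{thm_lower}
Assume (R). Then $G$ is one-ended and
$$Q\ge1+(1-17\varepsilon)\frac{\log T}{\log K}.$$
\end{theorem}

The second ingredient concerns chains of relators. Let $I=\mathbb{Z}\cap(\ell/20,\ell/10]$. For $r\in R$, let $r[k]$ be its prefix of length $k$, and let $r^{(k)}\in R$ be obtained by moving this prefix to the end. A \emph{gallery} is a finite or bi-infinite sequence $(r_i,k_i)\in R\times I$ such that $r_{i+1}$ and $r_i^{(k_i)}$ are distinct and have the same first letter. Given a root $y_0\in G$, its \emph{vertices} are defined by $y_i=y_{i-1}r_i[k_i]$. A stationary random bi-infinite gallery is \emph{balanced} if $k_0$ is uniform on $I$ and independent of $(r_0,(r_i,k_i)_{i<0})$.

We call $\omega:G\to[0,+\infty)$ \emph{tempered} if there exists $\xi_0\in Z$ such that
\begin{equation}\label{eq_temp}
\sum_{x\in G\setminus U}e^{-\eta|x|}\omega(x)^Q<+\infty
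\end{equation}
for every $\eta>0$ and every neighborhood $U$ of $\xi_0$ in $G\cup Z$. Given also $F:G\to\mathbb{R}$, we call a gallery \emph{flat} if
\begin{equation}\label{eq_flat}
|F(xy_i)-F(xy_j)|\le\omega(xy_i)+\omega(xy_j)\quad\text{for all }x\in G\text{ and all }i,j.
\end{equation}
This condition does not depend on the root.

\begin{theorem}\label{thm_rigid}
Assume (R). Let $F:G\to\mathbb{R}$ and let $\omega$ be tempered. Suppose that some balanced stationary random gallery is almost surely flat and has entropy rate
$$h\ge\log\#I+(1-18\varepsilon)\log T.$$
Then there exists $c\in\mathbb{R}$ such that $|F-c|\le\omega$ on $G$.
\end{theorem}

The third ingredient is deduced from the first two. Cubes $D,D'\in\cD_n$ are \emph{adjacent}, written $D\sim D'$, if $\dist(D,D')\le\delta_n$. For $f\in L^1(Z;\mathcal{H}^\alpha)$, let $f_D$ be its mean over $D$, and put
$$\nabla f(D)=\max_{D'\sim D}|f_D-f_{D'}|,\qquad\cE_n(f)=\sum_{D\in\cD_n}\nabla f(D)^Q.$$
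Let $\cF_\tau$ be the family of curves of diameter at least $\tau$.

\begin{theorem}\label{thm_PI}
Assume (R). Then $\sup_n\Mod_n(\cF_\tau)<+\infty$ for every $\tau>0$, and
$$\cE_k(f)\le C\cE_n(f)\quad\text{for all }k\le n\text{ and all }f\in L^1(Z;\mathcal{H}^\alpha).$$
\end{theorem}

Theorems \ref{thm_lower}, \ref{thm_rigid} and \ref{thm_PI} are proved in Sections \ref{sec_lower}, \ref{sec_rigid} and \ref{sec_PI}. Section \ref{sec_main} verifies (R) for random groups and completes the proof of Theorem \ref{thm_main}.

\section{Proof of Theorem \ref{thm_lower}}\label{sec_lower}

We work in the Cayley graph of $G$. A \emph{cell} is the subgraph traced by a closed path labelled by an element of $R$. Greendlinger's lemma \cite[Theorem V.4.4]{LS77} says that in a $C'(\lambda)$ presentation with $\lambda\le1/6$, every non-empty reduced word representing $1$ contains a subword of some $r\in R$ of length greater than $(1-3\lambda)|r|$. Hence
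\begin{equation}\label{eq_Gr}
\begin{gathered}
\text{every non-trivial closed path with reduced label}\\
\text{has a subpath of length greater than $0.95\ell$ lying in a cell.}
\end{gathered}
\end{equation}
It follows that cells are embedded cycles and that balls of radius $0.4\ell$ are trees. In such a ball, $[y,z]$ denotes the segment from $y$ to $z$. A geodesic follows a cell for at most $\ell/2$ consecutive edges. The cells containing a given non-trivial path with reduced label $v$ correspond bijectively to $R(v)$. In particular, by \ref{eq_SC}, a non-backtracking path of length $P$ lies in at most one cell.

We say that a cell is \emph{inward} at one of its vertices $y$ if it contains the first $P$ edges of some geodesic from $y$ to $1$. No cell is inward at $y$ if $|y|<P$.

\begin{lemma}\label{lem_exit}
Assume (R).
\begin{enumerate}[label=(\arabic*)]
\item There are sets $L(y)\subseteq G$ with $\#L(y)\le16P+1$ such that $[y,z]\cap L(y)\cap L(z)\ne\emptyset$ whenever $|y^{-1}z|\le4P$.
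\item At most two cells are inward at any given vertex.
\item Two vertices at which a cell $c$ is not inward are at distance less than $3P$ along $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|y|>8P$. On each geodesic that starts within distance $4P$ of $y$ and ends at $1$, take the first vertex at distance $8P$ from $y$, and call it an \emph{exit} of $y$. We claim that $y$ has at most two exits.

For each exit $v$, fix the remaining part $\lambda_v$ of such a geodesic. Its first edge leads away from $y$. If $v\ne v'$, then the closed path $\lambda_v^{-1}[v,v']\lambda_{v'}$ has reduced label, and its middle part has length at most $16P$. The subpath given by (\ref{eq_Gr}) has at most $\ell/2$ edges in each geodesic. It therefore contains $[v,v']$ and the first $P$ edges of both $\lambda_v$ and $\lambda_{v'}$. If $v''$ were a third exit, the cells obtained from $(v,v')$ and $(v,v'')$ would share $P$ consecutive edges and so coincide. One of $[v,v']$, $[v,v'']$ would then contain the other. This is impossible, as their interior vertices are at distance less than $8P$ from $y$. The claim follows.

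Let $L(y)$ be the set of vertices of the segments from $y$ to its exits, or of $[y,1]$ if $|y|\le8P$. During its first $8P$ steps, every geodesic from $y$ to $1$ follows one of these at most two segments. This proves (2). For (1), let $v$ be the exit of $y$ on a geodesic from $z$ to $1$, or $v=1$ if $|y|\le8P$. The median of $y,z,v$ lies in $[y,z]$ and in $[y,v]$. It also lies on a geodesic from $z$ to $1$ within distance $4P$ of $z$, hence in $L(z)$.

For (3), suppose that $c$ is inward at neither $y$ nor $y'$, and that the shorter arc $\beta$ of $c$ from $y$ to $y'$ has length at least $3P$. Let $\lambda,\lambda'$ be geodesics from $y,y'$ to $1$. Each of them initially follows $c$ for fewer than $P$ steps. Removing the backtracking from $\lambda^{-1}\beta\lambda'$ therefore leaves a part $\beta_1$ of $\beta$ of length greater than $P$. In the resulting closed path, a subpath lying in $c$ has length at most $\ell/2+2P$. A subpath lying in another cell has fewer than $P$ edges in $\beta_1$, so its length is at most $\ell/2+P$. This contradicts (\ref{eq_Gr}).
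\end{proof}

The next lemma is a local form of Haagerup's inequality \cite{Haa79}. The proof is the usual argument with medians, compare \cite{CR05}.

\begin{lemma}\label{lem_Haa}
Assume (R). Let $\mu\ge0$ be supported in $\{x:|x|\le4P\}$, and put $\cA_\mu f(y)=\sum_x\mu(x)f(yx)$. Then $\|\cA_\mu\|_{2\to2}\le(16P+1)^{3/2}\|\mu\|_2$.
\end{lemma}

\begin{proof}
For $f\ge0$ and $o\in G$, let $f^o$ be the restriction of $f$ to $\{y:o\in L(y)\}$. Then $\sum_o\|f^o\|_2^2\le(16P+1)\|f\|_2^2$. For given $o$ and $y^{-1}z$, there are at most $4P+1$ pairs $(y,z)$ with $o\in[y,z]$. By Lemma \ref{lem_exit} (1) and the Cauchy--Schwarz inequality, for $f,g\ge0$,
$$\langle f,\cA_\mu g\rangle\le\sum_o\sum_{y,z:\,o\in[y,z]}\mu(y^{-1}z)f^o(y)g^o(z)\le(4P+1)^{1/2}\|\mu\|_2\sum_o\|f^o\|_2\|g^o\|_2.$$
One more application of the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We now replace a short path by the complementary arc of a random cell. This is an averaged version of the step by which round trees are grown in \cite{Mac12,Mac16}.

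\begin{proof}[Proof of Theorem \ref{thm_lower}]
Let $p=1+(1-17\varepsilon)\log T/\log K$. Since $T\ge K$, we have $3/2\le p\le2\log T/\log K$. It suffices to prove that $\ell^pH^1(G)=0$. Indeed, a group with more than one end has a non-zero class represented by a $\{0,1\}$-valued function, and (\ref{eq_BP}) gives $Q\ge p$.

Let $F$ represent a class, and put
$$\mathcal{N}(F)=\max_{|u|\le b}\|F(\cdot\,u)-F\|_p,\qquad\Phi(y)=\max_{|u|\le b}|F(yu)-F(y)|.$$
Then $\|\Phi\|_p\le(2q^b)^{1/p}\mathcal{N}(F)$. Let $w,w'$ be independent uniform reduced words of length $6b$, and let $\cA F(y)=\mathbb{E}F(yw)$. We claim that
\begin{equation}\label{eq_contract}
\mathcal{N}(\cA F)\le\tfrac12\mathcal{N}(F).
\end{equation}
Since $\|\cA F-F\|_p\le6\mathcal{N}(F)$, the claim implies that $\cA^jF-F$ converges in $\ell^p$ and that $\lim_j\cA^jF$ is constant. So the class of $F$ is zero.

Fix $u$ with $|u|\le b$. For $y\in G$, put $z=yw$ and $z'=yuw'$, so that
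$$\cA F(yu)-\cA F(y)=\mathbb{E}[F(z')-F(z)].$$
The outcomes with $z=z'$ contribute nothing, and we discard them. Let $v$ be the label of $[z,z']$, so $|v|\le13b$. Choose a cell $c$ uniformly among those that contain $[z,z']$ and are not inward at $z$. By \ref{eq_LB} and Lemma \ref{lem_exit} (2), each cell is chosen with conditional probability at most
\begin{equation}\label{eq_cellprob}
2/\#R(v)\le2q^{14b}/T.
\end{equation}
Starting at $z'$, mark every $b$-th vertex of the arc of $c$ complementary to $[z,z']$. There are at most $2\ell/b$ marked vertices, and $|F(z')-F(z)|$ is at most the sum of $\Phi$ over them. Call a marked vertex \emph{near} if its distance to $z$ along $c$ is less than $3P$, and \emph{far} otherwise. We estimate the $\ell^p$-norms, in the variable $y$, of the two contributions.

\emph{Far vertices.} Let $\mathcal{K}(y,x)$ be the probability that $x$ is a far vertex. Then $\sum_x\mathcal{K}(y,x)\le2\ell/b$. If $x$ is far, then $c$ is inward at $x$ by Lemma \ref{lem_exit} (3). Given $x$, there are thus at most two choices for $c$, and then at most $6P$ choices for $z$. Since $\sum_y\mathbb{P}(yw=z)=1$, we get $\sum_y\mathcal{K}(y,x)\le24Pq^{14b}/T$ from (\ref{eq_cellprob}). By the Schur test, the far contribution is at most
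$$\Big(\Big(\frac{2\ell}{b}\Big)^{p-1}\frac{48Pq^{15b}}{T}\Big)^{1/p}\mathcal{N}(F)=\frac14\Big(\Big(\frac{8\ell}{b}\Big)^{p-1}\frac{192Pq^{15b}}{T}\Big)^{1/p}\mathcal{N}(F).$$
For large $K_0$, we have $8\ell/b\le K^{1+\varepsilon}$, so $(8\ell/b)^{p-1}\le T^{1-16\varepsilon}$. Also $192Pq^{15b}\le T^{16\varepsilon}$. Hence the far contribution is at most $\frac14\mathcal{N}(F)$.

\emph{Near vertices.} By (\ref{eq_cellprob}), at the cost of a factor $2$ we may choose $c$ uniformly among all the cells containing $[z,z']$. For this choice, the probability $\mu(x)$ that $yx$ is a near vertex does not depend on $y$. The near contribution is at most $2\|\cA_\mu\Phi\|_p$. The function $\mu$ is supported in $\{|x|\le4P\}$, and $\|\mu\|_1\le6P/b+2\le40/\varepsilon$.

We claim that $\mu(x)\le4q^{-6b}$. If $yx$ is near, then $z'\in[z,yx]$ or $z\in[z',yx]$. In the first case, since we are in a tree, $z'\in[yu,yx]$ or $z'\in[yu,z]$. So $w'$ is a prefix of the reduced word of $u^{-1}x$ or of $u^{-1}w$, which has probability at most $2q^{-6b}$. In the second case, similarly, $w$ is a prefix of the reduced word of $x$ or of $uw'$. The claim follows.

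For large $K_0$, Lemma \ref{lem_Haa} now gives $\|\cA_\mu\|_{2\to2}\le\frac12q^{-2b}$. The norms of $\cA_\mu$ on $\ell^1$ and $\ell^\infty$ are at most $40/\varepsilon$, and $2\min\{1/p,1/p'\}\ge1/p$. By interpolation, the near contribution is at most
$$\frac{80}{\varepsilon}\Big(\frac12q^{-2b}\Big)^{1/p}(2q^b)^{1/p}\mathcal{N}(F)=\frac{80}{\varepsilon}q^{-b/p}\mathcal{N}(F)\le\frac{80}{\varepsilon}K^{-\varepsilon/4}\mathcal{N}(F),$$
where we used $q^b\ge T^{\varepsilon/2}$ and $p\le2\log T/\log K$. For large $K_0$ this is at most $\frac14\mathcal{N}(F)$, which proves (\ref{eq_contract}).
\end{proof}

\section{Proof of Theorem \ref{thm_rigid}}\label{sec_rigid}

In a rooted gallery, let $c_i$ be the cell obtained by reading $r_i$ from $y_{i-1}$. The definition says that $c_i$ and $c_{i+1}$ are distinct and leave $y_i$ through the same edge. Put $\Lambda=\#I/P$, so that $\Lambda\ge K/100>1$.

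\begin{lemma}\label{lem_gallery}
Assume (R). For a gallery of length $j$, the word $r_1[k_1]\cdots r_j[k_j]$ is the unique geodesic word representing $y_0^{-1}y_j$. At most $P^j$ galleries of length $j$ have a given value of $y_0^{-1}y_j$.
\end{lemma}

\begin{proof}
The word is reduced. Let $\beta$ be the corresponding path. A subpath of $\beta$ of length at least $2P$ has $P$ consecutive edges in some segment $[y_{i-1},y_i]$. If it lies in a cell, then this cell is $c_i$, and since $c_{i\pm1}\ne c_i$, it has fewer than $P$ edges in each neighboring segment. In particular, $\beta$ follows no cell for more than $\ell/8$ steps.

Suppose that $\lambda\ne\beta$ is a geodesic with the same endpoints. After removing the backtracking from $\beta\lambda^{-1}$, we get a non-trivial closed path which follows no cell for more than $\ell/8+\ell/2$ steps. This contradicts (\ref{eq_Gr}).

Thus $y_0$ and $y_j$ determine $\beta$. By the first paragraph, $\beta$ has exactly $j$ maximal subpaths of length at least $2P$ lying in a cell, and $y_i$ is one of the last $P$ vertices of the $i$-th of them. So there are at most $P^j$ choices for $(k_1,\ldots,k_j)$, and each determines $(r_1,\ldots,r_j)$ by \ref{eq_SC}.
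\end{proof}

For the rest of this section, we assume the hypotheses of Theorem \ref{thm_rigid} and take $y_0=1$. Since the gallery is balanced, each block of $j$ symbols has probability at most $(\#I)^{-j}$. By Lemma \ref{lem_gallery} and stationarity,
\begin{equation}\label{eq_Frostman}
\mathbb{P}(y_i=g)\le\Lambda^{-|i|}\quad\text{for all }g\in G,\ i\in\mathbb{Z}.
\end{equation}

\begin{lemma}\label{lem_limit}
Almost surely, for every $x\in G$, the limits of $F(xy_i)$ as $i\to+\infty$ and as $i\to-\infty$ exist and have the same value $a(x)$. Moreover, $|F-a|\le\omega$.
\end{lemma}

\begin{proof}
The vertices $y_i$ lie on a geodesic line, with endpoints $\xi_\pm\in Z$. If $\xi_+$ equals a given point, then for $i>0$ the vertex $y_i$ lies within bounded distance of a given ray, which leaves $O(i)$ possible values. By (\ref{eq_Frostman}), the law of $\xi_+$ has no atoms. The same holds for $\xi_-$. So $x\xi_\pm\ne\xi_0$ almost surely.

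For a neighborhood $U$ of $\xi_0$, (\ref{eq_temp}) and (\ref{eq_Frostman}) give
$$\mathbb{E}\left[\omega(xy_i)^Q1_{\{xy_i\notin U\}}\right]\le C_{x,U,\eta}\,\Lambda^{-|i|}e^{\eta\ell|i|},$$
which is summable in $i$ for small $\eta$. Letting $U$ run through a countable neighborhood basis, we find that $\omega(xy_i)\to0$ almost surely as $|i|\to+\infty$. The assertions now follow from (\ref{eq_flat}).
\end{proof}

Thus the random element $a\in\mathbb{R}^G$ is a function of the past $(r_i,k_i)_{i\le0}$, and it is \emph{also} a function of the future $(r_i,k_i)_{i\ge1}$. Let $\nu$ be its law. The group acts on $\mathbb{R}^G$ on the right by $(a\cdot g)(x)=a(xg^{-1})$. We write $\nu\cdot g$ for the image of $\nu$, and $\|\cdot\|$ for the total variation norm. Put $\kappa=\sqrt{\varepsilon}+1/K$.

\begin{lemma}\label{lem_invariant}
We have $\|\nu\cdot s-\nu\|\le C_m\kappa$ for every $s\in S$.
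\end{lemma}

\begin{proof}
Let $r=r_0^{(k_0)}$. Extend $r$ periodically to a sequence of letters $(x_j)_{j\in\mathbb{Z}}$, with first letter $x_1$. Define a bijection of $\mathbb{R}^G\times R$ by $\Theta(a,r)=(a\cdot r[1],r^{(1)})$, and let $a_j$ be the first component of $\Theta^j(a,r)$.

Firstly, we use the past. The element $a^-=a\cdot y_{-1}$ is a function of $(r_i,k_i)_{i<0}$, and $(a,r)=\Theta^{k_0}(a^-,r_0)$. Since $k_0$ is uniform on the interval $I$ and independent of $(a^-,r_0)$,
\begin{equation}\label{eq_shift}
\left\|\mathrm{Law}(a_j,x_j,x_{j+1})-\mathrm{Law}(a,x_0,x_1)\right\|\le\frac{2|j|}{\#I}\le\frac{50}{K}\quad\text{for }|j|\le t.
\end{equation}

Secondly, we use the future. Let $H$ denote the Shannon entropy. The entropy rate equals the conditional entropy of one symbol given all later symbols, so
$$h\le H(r_0,k_0\mid a)=H(r,k_0\mid a)\le H(r\mid a)+\log\#I.$$
By \ref{eq_UB} and the hypothesis on $h$, for large $K_0$,
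$$H(x_1,\ldots,x_t\mid a)\ge H(r\mid a)-\log(4t^2)\ge(1-19\varepsilon)t\log q.$$
Since $a_j$ is a function of $(a,x_1,\ldots,x_j)$, the left side is at most
$$\log(2m)+\sum_{j=1}^{t-1}H(x_{j+1}\mid a_j,x_j).$$
Hence $H(x_{j+1}\mid a_j,x_j)\ge(1-20\varepsilon)\log q$ for some $j$ with $1\le j<t$. By Pinsker's inequality, the conditional law of $x_{j+1}$ given $(a_j,x_j)$ is on average within $C_m\sqrt\varepsilon$ of the uniform law on $S\setminus\{x_j^{-1}\}$.

For distinct $s,s'\in S$, define the measure $\nu_{s,s'}=\mathbb{P}(a\in\cdot\,,\ x_0^{-1}=s,\ x_1=s')$. By the previous paragraph and (\ref{eq_shift}), changing the second index changes $\nu_{s,s'}$ by at most $C_m\kappa$. The same argument applied to $x_0,x_{-1},\ldots,x_{1-t}$ shows this for the first index. As $\#S\ge4$, any two ordered pairs of distinct letters are connected by at most three such changes. Since the measures $\nu_{s,s'}$ add up to $\nu$, each is within $C_m\kappa$ of $\nu/(2mq)$. Consequently, both
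$$\nu_s^+=\mathbb{P}(a\in\cdot\,,\ x_1=s)\qquad\text{and}\qquad\nu_s^-=\mathbb{P}(a\in\cdot\,,\ x_0=s)$$
are within $C_m\kappa$ of $\nu/(2m)$. Finally, (\ref{eq_shift}) with $j=1$ gives $\|\nu_s^+\cdot s-\nu_s^-\|\le50/K$.
\end{proof}

\begin{lemma}\label{lem_pairs}
We have $(\nu\otimes\nu)\{(a,a'):a\ne a'\}\le C_m\kappa$.
\end{lemma}

\begin{proof}
Call a set $E\subseteq G$ \emph{small} if $\sum_{y\in E}e^{-\eta|y|}<+\infty$ for all $\eta>0$. This notion is invariant under left translations. For $a,a'\in\mathbb{R}^G$, let
\begin{align*}
Y(a)&=\{y\in G:|F(xy)-a(x)|\le\omega(xy)\text{ for all }x\in G\},\\
V(a,a')&=\{z\in G:a(z^{-1})\ne a'(z^{-1})\}.
\end{align*}
Then $Y(a\cdot g)=g^{-1}Y(a)$ and $V(a\cdot g,a'\cdot g)=g^{-1}V(a,a')$. Let $\Omega$ be the invariant Borel set of pairs with $a\ne a'$ and $Y(a)\cap Y(a')\ne\emptyset$. By Lemma \ref{lem_limit}, $1\in Y(a)$ for $\nu$-almost every $a$, so we have to bound $(\nu\otimes\nu)(\Omega)$.

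We claim that for $(a,a')\in\Omega$, at least one of the non-empty sets $Y(a)\cap Y(a')$ and $V(a,a')$ is small. If $z\in V(a,a')$, then
$$2\omega(z^{-1}y)\ge|a(z^{-1})-a'(z^{-1})|>0\quad\text{for all }y\in Y(a)\cap Y(a').$$
By (\ref{eq_temp}), the part of $Y(a)\cap Y(a')$ outside any neighborhood of $z\xi_0$ is small. If $z\xi_0$ takes two different values as $z$ ranges over $V(a,a')$, then $Y(a)\cap Y(a')$ is small. Otherwise $V(a,a')$ lies in one coset of the stabilizer of $\xi_0$. This stabilizer is virtually cyclic and undistorted, hence small. The claim follows.

Let $E(a,a')=Y(a)\cap Y(a')$ if this set is small, and $E(a,a')=V(a,a')$ otherwise. This is a Borel map with $E(a\cdot g,a'\cdot g)=g^{-1}E(a,a')$. For $\eta>0$, let $\pi_{a,a'}$ be the probability measure on $E(a,a')$ proportional to $e^{-\eta|y|}$. If $|g|\le2$, then $\pi_{a\cdot g,a'\cdot g}(y)$ and $\pi_{a,a'}(gy)$ differ by a factor of at most $e^{4\eta}$. By Lemma \ref{lem_invariant}, the measure $\pi=\int_\Omega\pi_{a,a'}\,\mathrm{d}(\nu\otimes\nu)$ on $G$ therefore satisfies
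$$\|\pi(g\,\cdot)-\pi\|\le e^{4\eta}-1+C_m\kappa\quad\text{for }|g|\le2.$$
The free group $\langle s_1^2,s_2^2\rangle$ acts freely on $G$ by left translations. So there are four disjoint sets $A_1^\pm,A_2^\pm\subseteq G$ with $G=A_i^+\cup s_i^2A_i^-$ for $i=1,2$. Hence
$$2\pi(G)\le\sum_{i=1}^2\left(\pi(A_i^+)+\pi(s_i^2A_i^-)\right)\le\pi(G)+2(e^{4\eta}-1+C_m\kappa).$$
Since $\pi(G)=(\nu\otimes\nu)(\Omega)$, letting $\eta\downarrow0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigid}]
Choose $\varepsilon$ and $K_0$ so that the bounds in Lemmas \ref{lem_invariant} and \ref{lem_pairs} are less than $1/4$. By Lemma \ref{lem_pairs}, $\nu$ has an atom $a_*$ of mass greater than $3/4$. By Lemma \ref{lem_invariant}, $\nu(\{a_*\cdot s\})>1/2$, so $a_*\cdot s=a_*$ for all $s\in S$. Thus $a_*$ is a constant function, and $|F-a_*|\le\omega$ by Lemma \ref{lem_limit}.
\end{proof}

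\section{Proof of Theorem \ref{thm_PI}}\label{sec_PI}

We assume (R) throughout this section. By Theorem \ref{thm_lower}, $G$ is one-ended and $Q>1$. By linear connectivity and Ahlfors regularity, two cubes of level $n$ at distance at most $A\delta_n$ are joined by a chain of at most $C_A$ successively adjacent cubes. We refer to this as \emph{chaining}.

The space $Z$ is approximately self-similar \cite[Proposition 3.3]{BK13}: there exists $L_0\ge1$ such that every ball of radius $\varrho\le1$, with the metric $d/\varrho$, has an $L_0$-bi-Lipschitz embedding into $Z$. Fix a sufficiently small $\tau\le1/(10L_0)$, and put
$$M_n=\Mod_n(\cF_\tau),\qquad M_n^*=\max_{j\le n}M_j.$$
By a theorem of Keith--Kleiner and Carrasco Piaggio \cite{Car13}, $Q$ is the critical exponent for these moduli. More precisely, the moduli of $\cF_\tau$ defined with any exponent $p>Q$ tend to zero, whereas $\inf_nM_n>0$; see \cite[Sections 1.3 and 3]{BK13}. H\"older's inequality then gives $M_n\le C_p(\#\cD_n)^{1-Q/p}$ for all $p>Q$. Hence
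\begin{equation}\label{eq_subexp}
1/C\le M_n\le C_\eta e^{\eta n}\quad\text{for every }\eta>0.
\end{equation}

We begin with three lemmas of a standard kind; compare \cite[Sections 2 and 3]{BK13}.

\begin{lemma}\label{lem_mod}
Let $0\le k\le n$ and $A\ge1$.
\begin{enumerate}[label=(\arabic*)]
\item If $\varphi:X\to Z$, where $X\subseteq Z$, multiplies all distances by a factor between $\delta_k/A$ and $A\delta_k$, then for every family $\cF$ of curves in $X$, the moduli $\Mod_{n-k}(\cF)$ and $\Mod_n(\varphi\cF)$ agree up to a factor $C_A$.
\item The curves of diameter at least $\delta_k/A$ in a ball of radius $A\delta_k$ have $\Mod_n\le C_AM_{n-k}$.
\item If $\cF\subseteq\cF_\tau$, then $\Mod_n(\cF)\le CM_{n-k}\Mod_k(\cF)$. In particular, $M_n\le CM_{n-k}M_k$.
\item If $k<k'\le n$, then the curves meeting both $B(\zeta,\delta_{k'})$ and $Z\setminus B(\zeta,\delta_k)$ have $\Mod_n\le C(k'-k)^{1-Q}M_n^*$.
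\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each set $\varphi(D\cap X)$, $D\in\cD_{n-k}$, meets at most $C_A$ cubes of level $n$, and conversely. We transfer an admissible function by summing over the sets that meet a given one.

(2) Let $\varrho=\delta_k/A$, and cover the ball by $C_A$ balls $B(\zeta,\varrho/8)$. Each curve has a subcurve of diameter at least $\varrho/2$ in one of the balls $B(\zeta,\varrho)$. The rescaling of this ball maps the subcurve to a member of $\cF_\tau$. Apply (1) and the subadditivity of the modulus.

(3) By (2), for each $D\in\cD_k$ there exists $\rho_D$ on $\cD_n$, supported within distance $C\delta_k$ of $D$, which is admissible for the curves of $\cF_\tau$ meeting $D$ and satisfies $\sum\rho_D^Q\le CM_{n-k}$. If $\rho$ is admissible for $\cF$ at level $k$, then $\sum_D\rho(D)\rho_D$ is admissible at level $n$, and the supports have bounded overlap.

(4) For $k\le j<k'$, apply (2) to the subcurves crossing the annulus $\{\delta_{j+1}\le d(\zeta,\cdot)\le\delta_j\}$, and average the $k'-k$ admissible functions. A cube of level $n$ meets boundedly many of these annuli.
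\end{proof}

\begin{lemma}\label{lem_potential}
Let $X,X'\subseteq Z$ be non-empty. If some cube of level $n$ meets both, then $\Mod_n(X,X')\ge1/C$. Otherwise there is a function $f$, equal to $0$ on the cubes of level $n$ meeting $X$ and to $1$ on those meeting $X'$, with $\cE_n(f)\le C\Mod_n(X,X')$.
\end{lemma}

\begin{proof}
In the first case, some curve from $X$ to $X'$ meets boundedly many cubes. In the second case, let $\rho$ be an optimal admissible function, and let $\widetilde\rho(E)$ be the sum of $\rho$ over the cubes within distance $C\delta_n$ of $E$. On $E\in\cD_n$, let $f$ be the minimum of $1$ and of the sums $\sum_{i=1}^j\widetilde\rho(E_i)$ over all chains $E_0\sim\cdots\sim E_j=E$, $j\ge0$, with $E_0\cap X\ne\emptyset$. Then $\cE_n(f)\lesssim\sum\rho^Q$. If $E$ meets $X'$, then by linear connectivity such a chain is followed within distance $C\delta_n$ by a curve from $X$ to $X'$. So $f=1$ on $E$.
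\end{proof}

\begin{lemma}\label{lem_continuum}
For every $A\ge1$ there exists $C_A$ with the following property. Let $k\le n$, $D\in\cD_k$, and let $X$ be a continuum with $\dist(X,D)\le A\delta_k$ and $\diam X\ge\delta_k/A$. Then for every $f$ there is a cube $E\in\cD_n$ meeting $X$ such that
\begin{equation}\label{eq_W}
|f_D-f_E|\le W_n(f,D):=C_A\sum_{j=k}^n\theta^{(j-k)/Q}\Bigg(\sum_{\substack{E'\in\cD_j\\ \dist(E',D)\le C_A\delta_k}}\nabla f(E')^Q\Bigg)^{1/Q}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_0\in X$ be a point closest to $D$, and let $l=\lceil\theta^{k-n}\rceil$. Since $X$ is connected, it contains points $\zeta_i$ with $d(\zeta_i,\zeta_0)=i\delta_k/(2Al)$ for $1\le i\le l$. Choose one of them uniformly at random, and let $E_j\in\cD_j$ be the cube containing it. For $k\le j\le n$, the cube $E_j$ takes each value with probability at most $C_A\theta^{j-k}$.

For $j>k$, the mean $f_{E_{j-1}}$ is an average of means over cubes of level $j$. By chaining, $|f_{E_j}-f_{E_{j-1}}|$ is at most the sum of $\nabla f$ over the cubes of level $j$ within distance $C\delta_j$ of $E_j$. By Jensen's inequality, its expectation is bounded by the $j$-th term of (\ref{eq_W}). Chaining also bounds $|f_D-f_{E_k}|$ by the term $j=k$. So $\mathbb{E}|f_D-f_{E_n}|\le W_n(f,D)$.
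\end{proof}

Next we relate curves to galleries. For $x\in G$, choose a geodesic ray from $1$ passing within bounded distance of $x$, and let $D_x\in\cD_{|x|}$ contain its endpoint. Each cube is $D_x$ for boundedly many $x$, and each cube of level $n$ is within distance $C\delta_n$ of some $D_x$ with $|x|=n$.

A \emph{fan} of depth $J$ consists of a root $y_0$ and one gallery $(r_i,k_i)_{1\le i\le J}$ for every $(k_1,\ldots,k_J)\in I^J$, such that $r_i$ depends only on $k_1,\ldots,k_{i-1}$. Fans are modelled on the branching walls of \cite{BK15,Mac16}. If the $k_i$ are independent and uniform, then by Lemma \ref{lem_gallery} the end $y_J$ satisfies
\begin{equation}\label{eq_fanend}
\mathbb{P}(y_J=z)\le\Lambda^{-J}\quad\text{for all }z\in G.
\end{equation}

\begin{lemma}\label{lem_fan}
There exists $C_0$ such that for every $\gamma\in\cF_\tau$ and every $J$ there is a fan of depth $J$ with $|y_0|\le C_0$, each of whose vertices is within distance $C_0$ of a geodesic line joining two points of $\gamma$.
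\end{lemma}

\begin{proof}
Let $\lambda,\lambda'$ be rays from $1$ to two points of $\gamma$ at distance at least $\tau$. Let $n$ be large. Subdivide $\gamma$ finely between these two points, and join the $n$-th vertices of rays to consecutive subdivision points. This gives an edge path $\gamma_n$ from $\lambda(n)$ to $\lambda'(n)$, each of whose vertices is within bounded distance of the $n$-th vertex of a ray from $1$ to $\gamma$. With coefficients modulo $2$, the cycle $\lambda|_{[0,n]}+\gamma_n+\lambda'|_{[0,n]}$ is the sum of a finite set $\mathcal{W}$ of cells.

Fix $A>0$, to be chosen below. We first find a vertex of a cell of $\mathcal{W}$ far from both rays. Choose $k$, depending only on $A$, $\tau$ and $G$, such that $\lambda(i)$ and $\lambda'(j)$ are more than $2A+1$ apart whenever $i,j\ge k-A$. We take $n$ much larger than $k$. Add to $\lambda|_{[0,k]}+\lambda'|_{[0,k]}$ all the cells of $\mathcal{W}$ that have a vertex of length at most $k$. The resulting $1$-chain has boundary $\lambda(k)+\lambda'(k)$, and every edge with an endpoint of length less than $k$ cancels in it. So it contains a path from $\lambda(k)$ to $\lambda'(k)$ made of edges of cells of $\mathcal{W}$, whose vertices have lengths in $[k,k+\ell]$. Some vertex $x$ of this path is at distance more than $A$ from $\lambda\cup\lambda'$.

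We grow galleries from $x$, starting with a cell $c_1\in\mathcal{W}$ through $x$ with either orientation. Given $c_i$ and $k_i$, if $y_i\notin\lambda\cup\lambda'\cup\gamma_n$, then the edge by which $c_i$ leaves $y_i$ lies in an even number of cells of $\mathcal{W}$. We choose $c_{i+1}\ne c_i$ among them.

The vertices lying on geodesics from $x$ to $\lambda\cup\lambda'$ are within bounded distance of three fixed geodesics. So at most $C(1+i\ell)$ of them are within distance $i\ell$ of $x$, where $C$ does not depend on $A$. Choose $i_0$ with $\Lambda^{i_0}>C(1+i_0\ell)$, and let $A=i_0\ell$. The construction can always be carried out for $i_0$ steps, and by (\ref{eq_fanend}) it produces at least $\Lambda^{i_0}$ different ends. One of these ends, say $y$, lies on no geodesic from $x$ to $\lambda\cup\lambda'$.

By Lemma \ref{lem_gallery}, every continuation of the gallery from $x$ to $y$ is a geodesic, so it avoids $\lambda\cup\lambda'$. It can be continued until it reaches $\gamma_n$, and this must happen because $\mathcal{W}$ is finite. For large $n$ it takes more than $J$ steps. The first $J$ steps of these continuations form a fan rooted at $y$. Each vertex of this fan lies on a geodesic from $x$ to $\gamma_n$. Since $|x|\le k+\ell$, it is within bounded distance of a ray from $1$ to some $\zeta\in\gamma$. This ray is within bounded distance of a line joining $\zeta$ to a point of $\gamma$ at distance at least $\tau/2$ from $\zeta$. None of these bounds depends on $n$, $J$ or $\gamma$.
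\end{proof}

We say that a vertex $z$ is \emph{close} to a curve $\gamma$ if it is within distance $C_0$ of a line joining two points of $\gamma$. This relation is $G$-invariant. By hyperbolicity, there exists $A_0$ such that it implies
\begin{equation}\label{eq_close}
\dist(\gamma,D_z)\le A_0\delta_{|z|}\qquad\text{and}\qquad\diam\gamma\ge\delta_{|z|}/A_0.
\end{equation}

We measure the Poincar\'e inequality by a weighted version of the constants of Kusuoka--Zhou \cite{KZ92} and Kigami \cite{Kig23}. For $k\le n$, $D\in\cD_k$ and $E\in\cD_n$, let
$$w_D(E)=\left(1+\dist(D,E)/\delta_k\right)^{-\alpha-1},\qquad\cE_n(f;D)=\sum_{E\in\cD_n}w_D(E)\nabla f(E)^Q.$$
Let $\sigma_j$ be the least constant such that
$$\nabla f(D)^Q\le\sigma_j\,\cE_{k+j}(f;D)\quad\text{for all }k\ge0,\ D\in\cD_k\text{ and }f.$$
It is positive, and it is finite by chaining. For $k\le k'\le n$, Ahlfors regularity gives
$$\sum_{D'\in\cD_{k'}}w_{D'}(E)\le C,\qquad\sum_{D'\in\cD_{k'}}w_D(D')w_{D'}(E)\le Cw_D(E).$$
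To see the second bound, we may assume that $\dist(D,E)$ is much larger than $\delta_k$. For the terms with $\dist(D,D')\ge\dist(D,E)/3$, use $w_D(D')\lesssim w_D(E)$ and the first bound. For the others, use $w_{D'}(E)\lesssim(\delta_{k'}/\delta_k)^{\alpha+1}w_D(E)$ and $\sum_{D'}w_D(D')\lesssim(\delta_k/\delta_{k'})^\alpha$. It follows that
\begin{equation}\label{eq_sigma}
\cE_{k'}(f)\le C\sigma_{n-k'}\cE_n(f),\qquad\cE_{k'}(f;D)\le C\sigma_{n-k'}\cE_n(f;D).
\end{equation}

There exists $C_1\ge1$ such that $M_n^*\le C_1M_n$ for infinitely many $n$. This is clear if $(M_n)$ is unbounded, and follows from (\ref{eq_subexp}) otherwise. We call such $n$ \emph{records}.

\begin{proposition}\label{prop_main}
There exists $C$ such that $\sigma_iM_n\le CM_{n-i}$ for all records $n$ and all $0\le i\le n$.
\end{proposition}

\begin{proof}
For a record $n$, let $i\in[0,n]$ maximize $\sigma_i/M_{n-i}$. Suppose that along a sequence of records,
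\begin{equation}\label{eq_contra}
\sigma_iM_n/M_{n-i}\to+\infty.
\end{equation}
We pass to subsequences without changing the notation. By Lemma \ref{lem_mod} (3), the quantity in (\ref{eq_contra}) is at most $C\sigma_iM_i$, so $i\to+\infty$. By the choice of $i$,
\begin{equation}\label{eq_max}
\sigma_{i-j}\le\sigma_i\frac{M_{n-i+j}}{M_{n-i}}\le CM_j\sigma_i\quad\text{for }0\le j\le i.
\end{equation}

\emph{Step 1: blow-up.} Choose $k$, $D\in\cD_k$ and $f$, all depending on $n$, such that
\begin{equation}\label{eq_normal}
f_D=0,\qquad\nabla f(D)=1,\qquad\cE_{k+i}(f;D)\le2/\sigma_i.
\end{equation}
For all $A\ge1$ and $\eta>0$, uniformly in $n$, we have
\begin{equation}\label{eq_local}
\sum_{\substack{E\in\cD_{k+j}\\ \dist(E,D)\le A\delta_k}}\nabla f(E)^Q\le C_{A,\eta}e^{\eta j}\quad\text{for }\max\{-A,-k\}\le j\le i.
\end{equation}
For $j\ge0$ this follows from (\ref{eq_sigma}), (\ref{eq_max}) and (\ref{eq_subexp}). For $j<0$ it follows from the case $j=0$ by chaining, since means over coarser cubes are averages of means over cubes of level $k$.

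Choose $g=g_n$ with $|g|=k$ and $\dist(D_g,D)\le C\delta_k$. For $x\in G$ and large $n$, put
$$F_n(x)=f_{D_{gx}},\qquad\omega_n(x)=W_{k+i}(f,D_{gx}),$$
where $W$ is given by Lemma \ref{lem_continuum} with $A=A_0$. We take the constant in (\ref{eq_W}) large enough for the chaining in Step 4. We have
\begin{equation}\label{eq_Gromov}
|gx|=k+|x|-2(x|g^{-1}),\qquad(gx|g)=k-(x|g^{-1}).
\end{equation}
We may assume that $(x|g^{-1})$ is eventually constant in $n$ for each $x$. Let $G_A$ be the set of $x$ for which this constant is at most $A$. We may also assume that either $g^{-1}$ converges to a point $\xi_0\in Z$, or $g$ is constant. In the second case let $\xi_0\in Z$ be arbitrary. For every neighborhood $U$ of $\xi_0$, we then have $G\setminus U\subseteq G_A$ for some $A$.

Let $x\in G_A$ with $|x|=l$. By (\ref{eq_Gromov}), for large $n$, the cube $D_{gx}$ has level in $[k+l-2A,k+l]$ and lies within distance $C_A\delta_k$ of $D$. For each level, the neighborhoods of these cubes that appear in (\ref{eq_W}) have bounded overlap. By (\ref{eq_local}) and Minkowski's inequality, for $0<\eta<\log(1/\theta)$,
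$$\Big(\sum_{x\in G_A,\,|x|=l}\omega_n(x)^Q\Big)^{1/Q}\le C_{A,\eta}\sum_{j\ge0}\theta^{j/Q}e^{\eta(l+j)/Q}\le C_{A,\eta}e^{\eta l/Q}.$$
The sequence $F_n(x)$ is also bounded for each $x$, by $f_D=0$, (\ref{eq_local}) and chaining at level $k+|x|$. So we may assume that $F_n\to F$ and $\omega_n\to\omega$ pointwise, and
\begin{equation}\label{eq_omega}
\sum_{x\in G_A,\,|x|\le l}\omega(x)^Q\le C_{A,\eta}e^{\eta l}\quad\text{for all }A,\ \eta>0,\ l\ge0.
\end{equation}
In particular, $\omega$ is tempered.

\emph{Step 2: most curves carry flat fans.} Fix $J$. Let $\mathcal{T}$ be the finite set of fans of depth $J$ with $|y_0|\le C_0$ whose galleries are all flat with respect to $F$ and $\omega$. Let $\mathcal{G}$ consist of the curves $\gamma\in\cF_\tau$ such that all vertices of some fan in $\mathcal{T}$ are close to $\gamma$. We claim that for large $n$,
\begin{equation}\label{eq_most}
\Mod_n(\mathcal{G})\ge M_n/2.
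\end{equation}

By Lemma \ref{lem_fan}, there is a finite list of triples $(x,y,y')$ with
$$|F(xy)-F(xy')|>\omega(xy)+\omega(xy')$$
such that for every $\gamma\in\cF_\tau\setminus\mathcal{G}$, the vertices $y,y'$ of some triple are close to $\gamma$. By subadditivity, it suffices to fix one triple and to show that the family $\cF$ of curves in $\cF_\tau$ close to both $y$ and $y'$ has $\Mod_n(\cF)=o(M_n)$.

Let $\cF'$ consist of the curves in $\cF$ that meet $B(x^{-1}\xi_0,\delta_j)$, and let $\cF''=\cF\setminus\cF'$. Since $n$ is a record, Lemma \ref{lem_mod} (4) gives $\Mod_n(\cF')\le Cj^{1-Q}M_n$ for large $j$ and $n\ge j$. So it is enough to prove that $\Mod_n(\cF'')=o(M_n)$ for each fixed $j$. In the next paragraph, constants may depend on $j$ and on the triple.

There exists $\beta>0$ such that $|F_n(xy)-F_n(xy')|\ge\omega_n(xy)+\omega_n(xy')+\beta$ for large $n$. If $\gamma\in\cF''$, then $gxy$ and $gxy'$ are close to $gx\gamma$. By (\ref{eq_close}) and Lemma \ref{lem_continuum}, the curve $gx\gamma$ meets two cubes $E,E'\in\cD_{k+i}$ with $|f_E-f_{E'}|\ge\beta$. The cubes meeting a curve are connected under adjacency, so $\nabla f/\beta$ is admissible for $gx\cF''$ at level $k+i$. Outside $B(x^{-1}\xi_0,\delta_j)$, the Gromov products $(x\zeta|g^{-1})$ are uniformly bounded for large $n$. Hence, on this set, $gx$ multiplies distances by a factor comparable to $\delta_k$, and its image lies within distance $C\delta_k$ of $D$. By (\ref{eq_normal}) and Lemma \ref{lem_mod} (1), we get $\Mod_i(\cF'')\le C/\sigma_i$. By Lemma \ref{lem_mod} (3) and (\ref{eq_contra}),
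$$\Mod_n(\cF'')\le CM_{n-i}/\sigma_i=o(M_n).$$
This proves (\ref{eq_most}). In particular, $\mathcal{T}\ne\emptyset$.

\emph{Step 3: a random gallery of large entropy.} For $\mathsf{T}\in\mathcal{T}$, let $\pi_{\mathsf{T}}$ be the law of its end $y_J$ for independent uniform $k_1,\ldots,k_J$. Let $\pi$ minimize $\Sigma=\sum_z\pi(z)^{Q'}$ over the convex hull of these laws. Minimality gives $\sum_z\pi_{\mathsf{T}}(z)\pi(z)^{Q'-1}\ge\Sigma$ for every $\mathsf{T}$. By (\ref{eq_fanend}), the function
$$\varphi=\Lambda^{-J}\pi^{Q'-1}/\Sigma$$
has sum at least one over the set of ends of each $\mathsf{T}\in\mathcal{T}$. Moreover, $\sum\varphi^Q=\Lambda^{-JQ}\Sigma^{1-Q}$.

Let $n$ be large. By (\ref{eq_close}) and Lemma \ref{lem_mod} (2), for each end $z$ there exists $\rho_z$ on $\cD_n$, supported within distance $C\delta_{|z|}$ of $D_z$, which is admissible for the curves close to $z$ and satisfies $\sum\rho_z^Q\le CM_n^*\le CM_n$. Then $\sum_z\varphi(z)\rho_z$ is admissible for $\mathcal{G}$. Since $|z|\le C_0+J\ell$, each cube lies in at most $CJ$ of the supports. By (\ref{eq_most}),
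$$1\le CJ^{Q-1}\Lambda^{-JQ}\Sigma^{1-Q},$$
with $C$ independent of $J$. By Jensen's inequality, the entropy of $\pi$ satisfies
$$H(\pi)\ge-(Q-1)\log\Sigma\ge JQ\log\Lambda-O(\log J).$$

Choose $\mathsf{T}$ at random with the weights defining $\pi$, and then choose $k_1,\ldots,k_J$ independently and uniformly. This gives a random flat gallery of length $J$, in which each $k_j$ is uniform and independent of $(r_j,(r_l,k_l)_{l<j})$. The root takes boundedly many values, so this gallery has entropy at least $JQ\log\Lambda-O(\log J)$. Shift it by a uniform element of $\{1,\ldots,J\}$, and take a subsequential limit in law as $J\to+\infty$. The limit is a stationary random gallery. It is flat and balanced, as these are closed conditions on the laws of finite blocks. By subadditivity and concavity of the entropy, as in Misiurewicz's proof of the variational principle \cite[Section 8.2]{Wal82}, its entropy rate satisfies $h\ge Q\log\Lambda$. By Theorem \ref{thm_lower}, for large $K_0$,
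\begin{align*}
h-\log\#I&\ge(Q-1)\log\Lambda-\log P\\
&\ge(1-17\varepsilon)\frac{\log(K/100)}{\log K}\log T-\log(3t)\ge(1-18\varepsilon)\log T.
\end{align*}
Theorem \ref{thm_rigid} now provides $c\in\mathbb{R}$ with $|F-c|\le\omega$.

\emph{Step 4: contradiction.} Fix $j\ge0$, and let $D'\sim D$, possibly $D'=D$. For each cube $E\subseteq D'$ of level $k+j$, choose $x$ with $|gx|=k+j$ and $\dist(D_{gx},E)\le C\delta_{k+j}$. By chaining, $|f_E-F_n(x)|\le\omega_n(x)$. We have $(gx|g)\ge k-A$ for a constant $A$ independent of $j$ and $n$. By (\ref{eq_Gromov}), $|x|\le j+2A$, and $x\in G_A$ for large $n$. Each $x$ is chosen for boundedly many $E$. Since $\mathcal{H}^\alpha(E)\lesssim\theta^{\alpha j}\mathcal{H}^\alpha(D')$, Jensen's inequality and (\ref{eq_omega}) give
$$\varlimsup_{n\to+\infty}\max_{D'\sim D}|f_{D'}-c|^Q\le C\theta^{\alpha j}\sum_{x\in G_A,\,|x|\le j+2A}\left(|F(x)-c|+\omega(x)\right)^Q\le C_\eta\theta^{\alpha j}e^{\eta j}.$$
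Taking $\eta$ small and letting $j\to+\infty$, we obtain $\nabla f(D)\to0$. This contradicts (\ref{eq_normal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_PI}]
Given $i$, choose a record $n\ge i$. Proposition \ref{prop_main} gives $\sigma_i\le CM_n^*/M_n\le CC_1$. So the energy inequality follows from (\ref{eq_sigma}).

Suppose that $(M_n)$ is unbounded. Then $M_n\to+\infty$ along the records, and Proposition \ref{prop_main} with $i=n$ shows that $\sigma_n\to0$ along them. By (\ref{eq_sigma}), there exists $j\ge1$ such that $\cE_k(f)\le\frac12\cE_{k+j}(f)$ for all $k$ and $f$. Fix $k$ and two cubes $D,D'\in\cD_k$ at distance at least $\tau$. For $l\ge1$, Lemma \ref{lem_potential} gives $f$ with $f_D=0$, $f_{D'}=1$ and $\cE_{k+lj}(f)\le CM_{k+lj}$. By chaining, $\cE_k(f)\ge1/C$. Hence $M_{k+lj}\ge2^l/C$, which contradicts (\ref{eq_subexp}). So $(M_n)$ is bounded. Lemma \ref{lem_mod} (2) with $k=0$ extends this to every $\tau>0$.
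\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

\begin{lemma}\label{lem_random}
Let $d_m=1/(2K_0)$. If $1\le N(\ell)\le q^{d_m\ell}$, then (R) holds a.a.s.
\end{lemma}

\begin{proof}
If words of length at most $\ell$ are used, then the probability that some relator is shorter than $0.99\ell$ is at most $C_mNq^{-\ell/100}\to0$. We condition on the lengths, which determine $T$, $t$ and $b$. Since $\ell\le T\le2\ell q^{d_m\ell}$, we have $t\to+\infty$, and $K\ge K_0$ for large $\ell$.

The law of a uniform cyclically reduced word is invariant under rotation. It is at most twice the law of a uniform reduced word, in which each letter, given the preceding ones, takes any prescribed value with probability at most $1/q$. By a \emph{window} we mean an interval of cyclic positions in a relator, together with a direction of reading.

\emph{Condition} \ref{eq_SC}. Consider two distinct windows of length $P$. If they overlap and have opposite directions, then they cannot carry the same word, since no non-empty reduced word is its own inverse. Otherwise, rotate the relators so that neither window wraps around, and reveal the letters in order. If the two words agree, then each letter of the later window is determined by earlier letters. This has probability at most $4q^{-P}$. So \ref{eq_SC} fails with probability at most $4T^2q^{-3t}\to0$.

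\emph{Condition} \ref{eq_UB}. Cut each relator into blocks with lengths in $[t,2t)$. Classify the windows of length $t$ by their direction and by the position of their left end in its block. There are at most $4t$ classes, and the windows in one class are disjoint. The probability that $t$ given windows of one class all carry a given word is at most $(2q^{-t})^t$. So \ref{eq_UB} fails with probability at most
$$4t\cdot2q^t\binom{T}{t}(2q^{-t})^t\le\frac{8tq^t(2q)^t}{t!}\to0.$$

\emph{Condition} \ref{eq_LB}. It suffices to treat $|v|=13b$. For large $\ell$, the relators contain at least $T/(60b)$ disjoint windows of length $13b+2$. Given all the letters outside such a window, there are at most $q^{13b+2}$ ways to fill it, and at least one of them has $v$ in the middle. So $\#R(v)$ stochastically dominates a binomial variable with mean at least $Tq^{-13b-2}/(60b)\ge2Tq^{-14b}\ge T^{1/2}$. By the Chernoff bound, \ref{eq_LB} fails with probability at most $2q^{13b}\exp(-T^{1/2}/8)\to0$.

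\emph{The free subgroup.} Let $l=\lceil\ell/2\rceil$. At most $C_m3^{l/2}$ words of length $l$ occur in reduced products of $s_1^{\pm2}$ and $s_2^{\pm2}$. The probability that some entry of $R$ begins with one of them is at most $C_mT3^{l/2}q^{-l}\le C_mTq^{-\ell/4}\to0$. If none does and \ref{eq_SC} holds, then $s_1^2$ and $s_2^2$ freely generate a subgroup by (\ref{eq_Gr}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_random}, we may assume (R). Then $G$ is hyperbolic, and by Theorem \ref{thm_lower} it is one-ended with $Q>1$.

(i) Let $X,X'$ be disjoint continua with $\delta_n\le\diam X\le\diam X'$, and write $\Delta=\Delta(X,X')$. Let $k\le n$ be minimal with $\delta_k\le\diam X$, so that $\diam X\asymp\delta_k$.

Every curve from $X$ to $X'$ has a subcurve of diameter at least $\min\{\Delta,1\}\delta_k$ within distance $\delta_k$ of $X$. By Lemma \ref{lem_mod} (2) and Theorem \ref{thm_PI}, $\Mod_n(X,X')$ is bounded above in terms of a lower bound for $\Delta$. For large $\Delta$, Lemma \ref{lem_mod} (4) gives $\Mod_n(X,X')\le C(\log\Delta)^{1-Q}$. These two bounds yield $\psi$.

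For the lower bound, by Lemma \ref{lem_potential} we may assume that no cube of level $n$ meets both continua. Let $f$ be the function given by that lemma, and let $D\in\cD_k$ meet $X$. We apply Lemma \ref{lem_continuum} to $X$ and to $X'$, with $A=C(1+\Delta)$. By Theorem \ref{thm_PI},
$$1\le|f_D|+|f_D-1|\le C_A\sum_{j=k}^n\theta^{(j-k)/Q}\cE_j(f)^{1/Q}\le C_A\cE_n(f)^{1/Q}\le C_A\Mod_n(X,X')^{1/Q}.$$
So $\Mod_n(X,X')$ is bounded below in terms of an upper bound for $\Delta$, which yields $\phi$.

(ii) In view of (\ref{eq_BP}), let $p\le Q$, and let $f$ satisfy (\ref{eq_Besov}). By Jensen's inequality,
$$\sum_{n\ge0}\sum_{D\in\cD_n}\nabla f(D)^p\lesssim\sum_{n\ge0}\delta_n^{-2\alpha}\iint_{d(\xi,\zeta)\le C\delta_n}|f(\xi)-f(\zeta)|^p\,\mathrm{d}\mathcal{H}^\alpha(\xi)\,\mathrm{d}\mathcal{H}^\alpha(\zeta)<+\infty.$$
Since $p\le Q$, it follows that $\cE_n(f)\to0$. By Theorem \ref{thm_PI}, $\cE_k(f)=0$ for every $k$. So $f$ has the same mean over all cubes, and it is constant almost everywhere. Therefore $\ell^pH^1(G)=0$.
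\end{proof}

\end{document}
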